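\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Noncollapsed four-dimensional gradient steady solitons]
{Noncollapsed four-dimensional gradient steady Ricci solitons with arbitrary second Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete noncollapsed gradient steady Ricci soliton, asymptotic to the round cylinder $\mathbb R\times S^3/\Gamma$, on the minimal resolution of a cyclic quotient singularity $\mathbb C^2/\Gamma$ whenever this resolution contains no $(-2)$-curve. In particular, noncollapsed, non-Ricci-flat steady solitons in dimension four can have any second Betti number.
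\end{abstract}

\maketitle

\section{The results}

A {\it gradient steady Ricci soliton} is a complete Riemannian manifold $(M^n,g)$ together with a {\it potential function} $f$ such that
$$Ric+\nabla^2f=0. \eqno(1.1)$$
These solitons are the expected models for Type II singularities of the Ricci flow. By Perelman \cite{P}, every blow-up limit at a finite-time singularity of a compact flow is $\kappa$-noncollapsed on all scales. A basic problem is therefore to find all noncollapsed steady solitons.

For $n=3$, Brendle \cite{Bre} proved that the Bryant soliton \cite{Bry} is the only nonflat one. For $n=4$, Cao and Cui \cite{CC} obtained curvature estimates for steady solitons whose scalar curvature $R$ tends to zero at infinity, and Chan \cite{Chan} sharpened them to $|Rm|\le CR$. Bamler, Chow, Deng, Ma and Zhang \cite{BCDMZ} showed that the tangent flow at infinity of a non-Ricci-flat steady singularity model is $\mathbb R\times S^3/\Gamma$, or $\mathbb R^2\times S^2$, or a $\mathbb Z_2$-quotient of the latter. Classification results are now available under curvature positivity (Deng \cite{Deng}, Fang \cite{Fang}) and in cohomogeneity one (Deng--Wang \cite{DW}, Law \cite{Law2}); see also \cite{CL, Law1}.

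Examples, however, have been scarce. To our knowledge, the only simply connected, noncollapsed, non-Ricci-flat steady solitons known in dimension four are the Bryant soliton, the product of the three-dimensional Bryant soliton with a line, Lai's family on $\mathbb R^4$ \cite{Lai}, and Appleton's $U(2)$-invariant solitons on the line bundles $\mathcal O(-b)\to\mathbb{CP}^1$, $b\ge3$ \cite{App}. All of them have second Betti number at most one. The K\"ahler examples of \cite{BM, CD2} have more topology, but they are collapsed. In this paper we show that the list is far from complete.

For integers $b_1,\dots,b_k\ge2$, write
$$\frac pq=b_1-\cfrac1{b_2-\cfrac1{\cdots-\cfrac1{b_k}}}$$
in lowest terms, and let $\Gamma\subset U(2)$ be generated by ${\rm diag}(e^{2\pi i/p},e^{2\pi iq/p})$. Let $X=X(b_1,\dots,b_k)$ be the minimal resolution of $\mathbb C^2/\Gamma$, with its complex orientation. It is simply connected and retracts onto a chain of $k$ spheres with self-intersections $-b_1,\dots,-b_k$. The torus $T=(U(1)\times U(1))/\Gamma$ acts on it.

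On an oriented Riemannian four-manifold, let $a_1\le a_2\le a_3$ be the eigenvalues of $A=W^++\frac R{12}$ on $\Lambda^+$. As in \cite{CX}, the metric has {\it half positive (half nonnegative) isotropic curvature} if $a_1+a_2>0$ ($a_1+a_2\ge0$). We prove two theorems.

\begin{theorem}
Suppose that $b_i\ge3$ for all $i$. Then $X(b_1,\dots,b_k)$ carries a complete $T$-invariant gradient steady Ricci soliton $(g,f)$, with $R+|\nabla f|^2=1$, such that:

{\rm(a)} $g$ is $\kappa$-noncollapsed on all scales for some $\kappa>0$;

{\rm(b)} $g$ has half positive isotropic curvature, and in particular $R>0$;

{\rm(c)} for every sequence $x_j\to\infty$, the manifolds $(X,R(x_j)g,x_j)$ converge smoothly to the round cylinder $\mathbb R\times S^3/\Gamma$. Moreover,
$$\lim_{x\to\infty}R(x)\,d(x_0,x)=\frac32\qquad\mbox{and}\qquad\sup_X\frac{|Rm|}R<\infty.$$

Conversely, if some $b_i=2$, then $X(b_1,\dots,b_k)$ carries no $T$-invariant gradient steady Ricci soliton satisfying {\rm(b)}.
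\end{theorem}

\begin{theorem}
Suppose that $b_i\ge3$ for all $i$. Then, for every $0<\ep\le1$, the manifold $X(b_1,\dots,b_k)$ carries a complete $T$-invariant gradient expanding Ricci soliton with half nonnegative isotropic curvature which is asymptotic to the cone
$$\gamma_\ep=dr^2+\ep^2r^2g_{S^3/\Gamma}.$$
\end{theorem}

\begin{remark}
For $k=1$, the manifolds in Theorem 1.1 are exactly those of Appleton. For $k\ge2$ the second Betti number is $k$, so the solitons cannot have cohomogeneity one. The first new case is $X(3,3)$, whose end is a cylinder over the lens space $L(8,3)$. We do not prove that the new solitons are unique or stable, or that they occur as blow-up limits of compact flows.
\end{remark}

We obtain Theorem 1.1 from Theorem 1.2 by letting $\ep\to0$ and rescaling. The idea of producing steady solitons from expanders over thin cones is due to Lai \cite{Lai}, who used Deruelle's positively curved expanders \cite{Der}. Our expanders have neither nonnegative Ricci curvature nor trivial topology, and we must show that no topology is lost in the limit.

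For Theorem 1.2 we start at $\ep=1$ from the K\"ahler expander of Siepmann \cite{Sie} and Conlon--Deruelle \cite{CD1}, and count solutions modulo two. This strategy, the gauge, and the use of entropy for compactness come from the degree theory of Bamler and Chen \cite{BC}; small deformations of these K\"ahler expanders appear in \cite{BCC}. The degree in \cite{BC} is defined when a cover has no second homology, so it does not apply to $X$, and we give an independent argument. The new point is to count only expanders with half nonnegative isotropic curvature. This class is open and closed under deformation (Lemma 3.1), and over the flat cone it has exactly one member (Proposition 3.1).

\section{Preliminaries}

Until the last step of Section 5 we fix $b_1,\dots,b_k\ge3$. All constants may depend on $\Gamma$.

The orbit space $X/T$ is an unbounded convex polygon with $k+1$ vertices. The stabilizers are trivial over its interior, circles over its edges, and $T$ over its vertices.

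\begin{lemma}
No class in $H_2(X;\mathbb Z)$ has self-intersection $-2$. If $\Omega\subset X$ is a compact $T$-invariant smooth domain whose boundary is connected and has finite fundamental group, then $\Omega$ is simply connected.
\end{lemma}

\begin{proof}
In the basis given by the $k$ spheres, minus the square of a class $x\ne0$ equals
$$\sum_{i=1}^k(b_i-2)x_i^2+\Big(x_1^2+x_k^2+\sum_{i=1}^{k-1}(x_i-x_{i+1})^2\Big)\ge1+2.$$

The hypersurface $\partial\Omega$ contains no fixed point, since its normal there would be an invariant vector. Thus $\partial\Omega/T$ is a circle or an arc with endpoints on edges. As $\pi_1(\partial\Omega)$ is finite, it is an arc, and its endpoints lie on different edges, for otherwise $\partial\Omega\cong S^1\times S^2$. Hence $\Omega/T$ is a disc containing a vertex. So $\pi_1(\Omega)$ is generated by loops in a principal orbit, and these contract to a fixed point.
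\end{proof}

An {\it expander} is a complete Riemannian manifold $(M^4,g)$ with a vector field $V$ such that
$$2Ric+g=\cL_Vg. \eqno(2.1)$$
It is {\it gradient} if $V=\nabla F$. We then put $f=-F$ and $\Delta_f=\Delta+\nabla F\cdot\nabla$.

\begin{lemma}{\bf (Hamilton \cite{H86, H95})}
On an oriented gradient expander, after adding a constant to $F$,
$$\Delta F=R+2,\qquad R+|\nabla F|^2=F,\qquad \Delta_fR=-R-2|Ric|^2, \eqno(2.2)$$
$$\Delta_fF=F+2,\qquad \Delta_fe^{-F}=-(R+2)e^{-F}. \eqno(2.3)$$
Moreover, $a=a_1+a_2$ satisfies, in the barrier sense,
$$\Delta_fa\le-a-2(a_1^2+a_2^2)-4a_3a. \eqno(2.4)$$
On a gradient steady soliton, {\rm(2.4)} holds without the term $-a$.
\end{lemma}

We always use this normalization. Since $a_1+a_2+a_3=R/4$, the condition $a\ge0$ implies $0\le R\le F$ and $|\nabla F|^2\le F$.

Let $\cC=(\mathbb C^2\setminus\{0\})/\Gamma$, and let $\partial$ denote Euclidean derivatives on $\cC$. An expander is {\it asymptotic to $\gamma_\ep$} if the complement of a compact set is identified with $\{r>r_0\}\subset\cC$ in such a way that
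$$V=\tfrac12r\partial_r,\qquad|\partial^j(g-\gamma_\ep)|=O(r^{-2-j})\quad\mbox{for all }j\ge0. \eqno(2.5)$$
We regard these coordinates at infinity as part of the data. Using the flow of $V$, they extend to an open embedding $\cC\subset M$ on which $V=\frac12r\partial_r$. Each set $M\setminus\{r>\rho\}$, $\rho>0$, is compact.

Let $\phi_t$, $t>0$, be generated by $-V/t$, with $\phi_1={\rm id}$. Then $g(t)=t\phi_t^*g$ is a Ricci flow. On $\cC$ we have $\phi_t(x)=x/\sqrt t$ and $g_{ij}(x,t)=g_{ij}(x/\sqrt t)$. The estimates in (2.5) say precisely that $g(t)$ extends smoothly to $\cC\times[0,\infty)$ with $g(0)=\gamma_\ep$.

We shall use the following known results.

\begin{proposition}{\bf (Siepmann \cite{Sie}, Conlon--Deruelle \cite[Theorem A]{CD1})}
On the complex surface $X$, with the coordinates at infinity given by the resolution map, there is exactly one K\"ahler gradient expander asymptotic to the flat cone $\gamma_1$.
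\end{proposition}

The positivity hypothesis in \cite{CD1} holds because the canonical bundle has degree $b_i-2>0$ on the $i$-th sphere; see also \cite{CDS}. By uniqueness, this expander is $T$-invariant.

\begin{proposition}{\bf (Perelman \cite{P}, Lu \cite{Lu})}
For each $v>0$ there is $c>0$ with the following property. Let $g(t)$, $t\in[0,\tau]$, be a complete four-dimensional Ricci flow with bounded curvature. If at time $0$ we have $|Rm|\le\rho^{-2}$ on $B(x,\rho)$ and $\vol B(x,\rho)\ge v\rho^4$, then $|Rm|(x,t)\le(c\rho)^{-2}$ for $t\le\min\{\tau,(c\rho)^2\}$.
\end{proposition}

\begin{proposition}{\bf (\cite{CN, BKN, Kr})}
A complete nonflat Ricci-flat four-manifold with Euclidean volume growth is asymptotically locally Euclidean (ALE), with one end. If it is simply connected and $W^+=0$, then it is hyperk\"ahler and contains a homology class of self-intersection $-2$.
\end{proposition}

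\begin{proposition}{\bf (Brendle--Huisken--Sinestrari \cite{BHS})}
An ancient Ricci flow on a closed three-manifold with $Ric\ge cRg\ge0$, for a constant $c>0$, has constant sectional curvature.
\end{proposition}

Finally, we recall the linear theory of \cite{Der, BC}. Consider a $T$-invariant gradient expander asymptotic to $\gamma_\ep$. When $r$ is used as a weight, we replace it by a smooth invariant function $\ge1$ on $M$ which agrees with it near infinity. Fix $0<\alpha<1$. For $T$-invariant tensor fields of a given type, set
\begin{align*}
\cE^m&=\{u:\ r^2u\in C^{m,\alpha}(M,g)\},\\
\cD^m&=\{u\in\cE^{m+2}:\ \nabla_Vu\in\cE^m\},\\
\cS&=\{u:\ \sup r^{2+j}|\nabla^ju|<\infty\ \mbox{ for all }j\ge0\}.
\end{align*}
The first two are Banach spaces. The third is a Fr\'echet space which embeds continuously in both. On symmetric 2-tensors let $Lh=\Delta_fh+2Rm(h)$, where $Rm(h)_{ij}=R_{ikjl}h_{kl}$.

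\begin{lemma}
Suppose $R\ge0$. For $\lambda\ge0$ and $m=0,1$, the operator $\Delta_f-\lambda:\cD^m\to\cE^m$ is an isomorphism. The operator $L:\cD^0\to\cE^0$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
By (2.2) and (2.3), $F+2$ is comparable to $r^2$ and $\Delta_f(F+2)^{-1}\le-\frac12(F+2)^{-1}$. By exhaustion and the maximum principle, $(\Delta_f-\lambda)u=w$ has a unique solution tending to zero, and $\sup r^2|u|\le C\sup r^2|w|$. For $t\in[\frac12,1]$, the tensor $\phi_t^*u$ solves an inhomogeneous heat equation with uniformly controlled coefficients. The interior Schauder estimates which require H\"older continuity only in space \cite{Bra} bound $u$ in $\cE^{m+2}$. The equation then bounds $\nabla_Vu$ in $\cE^m$. Since $Rm$ and its derivatives decay, $L-\Delta_f$ is compact.
\end{proof}

We call the expander {\it nondegenerate} if $L:\cD^0\to\cE^0$ is invertible.

\section{4D gradient expanding solitons with half nonnegative isotropic curvature}

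For $0<\ep\le1$, let $\cM_\ep$ be the set of gradient expanders $(M,g,f)$ asymptotic to $\gamma_\ep$ such that

(i) $a_1+a_2\ge0$, for the orientation induced from $\cC$;

(ii) the action of $T$ on $\cC$ extends to an isometric action on $M$, and $M$ is equivariantly diffeomorphic to $X$ as an oriented manifold.

\noindent Two expanders are identified if there is an isometry between them which is the identity near infinity. Such an isometry is equivariant and preserves $F$. Put $\cM=\bigcup_\ep\cM_\ep$.

The cone $\gamma_\ep$ is conformally flat and has scalar curvature $6(1-\ep^2)/(\ep r)^2$. So for $\ep<1$ the elements of $\cM_\ep$ have $R>0$, by the strong maximum principle. Our first lemma shows that condition (i) is open.

\begin{lemma}
If a gradient expander asymptotic to $\gamma_\ep$, $\ep<1$, satisfies $a_1+a_2>-\frac13$ everywhere, then $a_1+a_2\ge0$.
\end{lemma}

\begin{proof}
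Let $v=-(a_1+a_2)$, which is negative near infinity. Using $4a_3=R+4v$ and $2(a_1^2+a_2^2)\ge v^2$ in (2.4), we get
$$\Delta_fv\ge-(1+R+3v)v.$$
If $v$ is positive somewhere, then $ve^F$ has a positive maximum. At that point (2.3) gives $\Delta_fv\le-(R+2)v$. Hence $3v\ge1$ there, a contradiction.
\end{proof}

\begin{proposition}
The set $\cM_1$ consists of exactly one element, the K\"ahler expander of Proposition 2.1, and this element is nondegenerate.
\end{proposition}

\begin{proof}
When $\ep=1$, the Ricci flow equation shows that all time derivatives of $g(t)$ vanish at $t=0$. Thus $g-\gamma_1$ and its derivatives decay faster than any power of $r$.

\smallskip
{\bf Step 1.} {\it The K\"ahler expander belongs to $\cM_1$.} The eigenvalues of $A$ are $0,0,R/4$, so we need $R\ge0$. By (2.2), $\Delta_fR\le-R-\frac12R^2$, whence $R\ge-2$. Also $R_-=\max\{-R,0\}$ satisfies $\Delta_fR_-\ge-(1+\frac R2)R_-$ weakly. Integrating this with respect to the Riemannian volume and using $\Delta F=R+2$, we obtain $\int(1+\frac R2)R_-\le0$. So $R$ takes no value in $(-2,0)$. As $R\to0$ at infinity, $R\ge0$.

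\smallskip
{\bf Step 2.} {\it Uniqueness.} Let $(M,g,f)\in\cM_1$. We construct a parallel self-dual form, in the spirit of Witten's proof of the positive mass theorem (cf. \cite{Nak}). Let $\omega_0$ be a self-dual form which near infinity equals the self-dual part of the Euclidean K\"ahler form. Then $d^*\omega_0$ decays rapidly.

On an ALE four-manifold, the Hodge Laplacian from 1-forms of order $r^{-3/2}$ to 1-forms of order $r^{-7/2}$, in the usual scale-invariant H\"older spaces, is Fredholm of index zero. An element of its kernel is closed and coclosed, by integration by parts. Since $M$ is simply connected, it is the differential of a harmonic function with a limit at infinity, and so it vanishes. Hence we can solve
$$(dd^*+d^*d)\beta=-2d^*\omega_0,\qquad\beta=O(r^{-3/2}).$$
The function $d^*\beta$ is harmonic and decays, so it is zero. Since $d^*d^+\beta=\frac12d^*d\beta$, the self-dual form $\omega=\omega_0+d^+\beta$ is harmonic, and $\nabla\omega=O(r^{-7/2})$. The Weitzenb\"ock formula reads
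$$\tfrac12\Delta|\omega|^2=|\nabla\omega|^2+\langle(\tfrac R2-2A)\omega,\omega\rangle\ge|\nabla\omega|^2+2(a_1+a_2)|\omega|^2.$$
Integrate it over large compact sets. The boundary term is $O(r^{-1/2})$, so $\nabla\omega=0$.

Thus $g$ is K\"ahler for a complex structure $J$ asymptotic to the standard one. As $\nabla^2F=Ric+\frac12g$ is $J$-invariant, $\nabla F$ is holomorphic. So on $\cC$ the tensor $J$ is dilation invariant, and hence standard. By Hartogs extension, the coordinates at infinity extend to a resolution $M\to\mathbb C^2/\Gamma$ (cf. \cite[Theorem A]{CDS}). By (2.1) the canonical bundle has positive degree on every compact curve, so there is no $(-1)$-curve. Therefore $M=X$, and Proposition 2.1 applies.

\smallskip
{\bf Step 3.} {\it Nondegeneracy.} This is known from \cite{NO, LT}; we include a short proof. Let $h\in\cD^0$ and $Lh=0$. Near infinity $\Delta_f|h|\ge-\frac14|h|$, while $e^{-F}$ and $F^{-1/2}$ are strict supersolutions of $\Delta_f+\frac14$. Comparing $|h|$ with $Ce^{-F}+\sigma F^{-1/2}$ and letting $\sigma\to0$, we get $|h|\le Ce^{-F}$. This justifies the integrations below.

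The operator $L$ preserves the $J$-invariant and the $J$-anti-invariant tensors. If $h$ is $J$-invariant, then the 2-form $\beta=h(J\cdot,\cdot)$ satisfies $(dd_f^*+d_f^*d)\beta=-\beta$, where $d_f^*$ is the adjoint of $d$ in $L^2(e^{-f})$. So $h=0$. If $h$ is $J$-anti-invariant, we view it as a $(0,1)$-form with values in $T^{1,0}M$. By the Bochner--Kodaira formula (cf. \cite{Ko}), $\int|\nabla h|^2-2\langle Rm(h),h\rangle$ is a positive multiple of $\int|\bar\partial h|^2+|\bar\partial^*h|^2$; the Ricci terms cancel because $h$ is symmetric. Hence
$$0=-\int\langle Lh,h\rangle\ge\frac12\int(R+2)|h|^2,$$
and again $h=0$.
\end{proof}

Next we derive estimates which are uniform in $\ep$. For the first one, compare the entropy bound in \cite{BC}.

\begin{proposition}
There is a constant $C$ such that Perelman's entropy satisfies $\mu(g,\tau)\ge-C$ for all $(M,g,f)\in\cM$ and $\tau>0$. Consequently, there is $\kappa>0$ such that
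$$R\le\rho^{-2}\ \mbox{ on }B(x,\rho)\quad\Longrightarrow\quad\vol B(x,\rho)\ge\kappa\rho^4. \eqno(3.1)$$
\end{proposition}

\begin{proof}
Each $\gamma_\ep$ is conformal to the unit cylinder over $S^3/\Gamma$. By conformal invariance of the Yamabe quotient,
$$\|w\|_4^2\le C\int_{\cC}\big(|\nabla w|^2+Rw^2\big),\qquad w\in C_c^\infty(\cC), \eqno(3.2)$$
holds on $(\cC,\gamma_\ep)$ with $C$ independent of $\ep$.

Fix $g$, $\tau_0>0$ and $w_1\in C_c^\infty(M)$ with $\|w_1\|_2=1$. Let $w^2$ solve the conjugate heat equation along $g(t)$, $0<t\le1$, with value $w_1^2$ at $t=1$. Put $\tau=\tau_0+1-t$ and $E=\int(4|\nabla w|^2+Rw^2)$. By \cite{P, CTY}, the quantity
$$\mathcal W(t)=\tau E-\int w^2\log w^2-2\log(4\pi\tau)-4$$
is nondecreasing. By Jensen's inequality, $\int w^2\log w^2\le2\log\int w^3$. Being asymptotically conical, $g$ satisfies a Euclidean Sobolev inequality with some constant $C_g$. By scaling, so does every $g(t)$. Thus $\int w^3\le\|w\|_4^2\le C_gE$. Together with $\mathcal W(t)\le\mathcal W(1)$, this shows that $E$ stays bounded as $t\to0$.

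Let $\chi$ be a logarithmic cut-off function which equals $1$ on $\{r\ge\rho\}$ and is supported in $\{r\ge\rho^2\}$. For small $t$, on the support of $\chi$ we have $\frac12\gamma_\ep\le g(t)\le2\gamma_\ep$ and $R_{g(t)}\ge\frac12R_{\gamma_\ep}$. (For $\ep=1$ the latter is just $R\ge0$.) By H\"older's inequality and (3.2),
\begin{align*}
\int w^3&\le4\|\chi w\|_4^2+4\|w\|_4^3\,\vol(\{\chi<1\})^{1/4}\\
&\le CE+C\|\nabla\chi\|_4^2\|w\|_4^2+4\|w\|_4^3\,\vol(\{\chi<1\})^{1/4}.
\end{align*}
Both $\|\nabla\chi\|_4$ and $\vol(\{\chi<1\})$ tend to zero as first $t\to0$ and then $\rho\to0$. Hence $\int w^3\le(C+1)E$ for small $t$, where $C$ does not depend on $g$. Therefore
$$\mathcal W(1)\ge\mathcal W(t)\ge\tau E-2\log(\tau E)-C'\ge-C''.$$
That this implies (3.1) is Perelman's noncollapsing argument; see \cite[Section 13]{KL}.
\end{proof}

\begin{proposition}
There are constants $C$, $C_1$, $C(j)$ such that every element of $\cM_\ep$, $0<\ep\le1$, satisfies
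$$|Rm|\le C(1+F)\quad\mbox{on }M, \eqno(3.3)$$
$$|\nabla^jRm|(x,t)\le C(j)(\ep r)^{-2-j}\quad\mbox{for }x\in\cC,\ \ 0\le t\le2(\ep r/C_1)^2. \eqno(3.4)$$
\end{proposition}

\begin{proof}
The cones $\gamma_\ep$ have uniformly bounded geometry at the scale $\ep r$. Apply Proposition 2.2 from an initial time $t'>0$ and let $t'\to0$. This gives (3.4) for $j=0$. The cases $j\ge1$ follow from Shi's local estimates with initial derivative bounds \cite[Theorem 3.29]{MT}.

Suppose (3.3) fails along a sequence $(M_i,g_i,f_i)$. Let $x_i$ maximize $|Rm|/(1+F_i)$, and rescale $g_i$ by $|Rm|(x_i)$. Before rescaling we have $|\nabla\sqrt{1+F_i}|\le\frac12$. So on rescaled balls of any fixed radius, $|Rm|\le2$ for large $i$, and $R+|\nabla F_i|^2\to0$. By (3.1) and Shi's estimates, a subsequence converges smoothly to a complete manifold $(Y,y_0)$ with $|Rm|(y_0)=1$ and Euclidean volume growth. Since $F_i-F_i(x_i)\to0$, the limit is Ricci-flat. Then $a_1+a_2\ge0$ and $a_1+a_2+a_3=0$ force $W^+=0$. By Proposition 2.3, $Y$ is ALE.

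We claim that $Y$ is simply connected. The orbit $Tx_i$ is connected and $|Rm|=1$ along it, while the curvature of $Y$ decays. So these orbits have bounded diameter. Let $\varrho$ be the Euclidean radius on the end of $Y$, transplanted to $M_i$. Fix a large $\rho$ and then take $i$ large. On the annulus $\{\rho/2<\varrho<2\rho\}$, every function $\varrho\circ\sigma$, $\sigma\in T$, differs from $d(x_i,\cdot)$ by $o(\rho)$ and has Hessian $O(1/\rho)$. By interpolation, its gradient differs from $\nabla\varrho$ by $o(1)$ as $\rho\to\infty$. Hence the $\rho$-level set of the $T$-average of $\varrho$ is a radial graph. It bounds an invariant domain whose interior is diffeomorphic to $Y$, and Lemma 2.1 proves the claim.

By Proposition 2.3, $Y$ contains a class of self-intersection $-2$. Then so does $X$, contradicting Lemma 2.1.
\end{proof}

We say that $P_i\in\cM_{\ep_i}$ {\it converge} to $P=(M,g,f)\in\cM_\ep$ if $\ep_i\to\ep$ and the following holds. After pulling back by equivariant diffeomorphisms which are the identity on a fixed region $\{r>r_1\}$, we have $(g_i,f_i)\to(g,f)$ smoothly on compact subsets of $M$, and $g_i(t)\to g(t)$ smoothly on compact subsets of $\{t\ge0,\ r>r_1\sqrt t\}$. Limits are unique, by the Arzel\`a--Ascoli theorem for isometries.

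\begin{theorem}
Every sequence $P_i\in\cM_{\ep_i}$ with $\ep_i\to\ep>0$ has a subsequence converging to an element of $\cM_\ep$.
\end{theorem}

\begin{proof}
By (3.4), for a fixed large $r_1$ the flows $g_i(t)$ subconverge smoothly on $\{t\ge0,\ r\ge r_1\sqrt t\}$. Let $K_i=M_i\setminus\{r>r_1\}$. The function $F_i=R+|\nabla F_i|^2$ is uniformly bounded on $\partial K_i$. Since $\Delta F_i\ge2$, it is uniformly bounded on $K_i$, and
$$2\vol(K_i)\le\int_{\partial K_i}|\nabla F_i|\le C.$$
By (3.3) and (3.1), the curvature, the injectivity radius and the diameter of $K_i$ are uniformly controlled. So a subsequence converges in the Cheeger--Gromov sense, together with the potentials, the coordinates at infinity and the isometric $T$-actions. The comparison maps can be chosen to be the identity on $\{r>2r_1\}$. The center of mass construction \cite{GK} makes them equivariant without changing them near infinity. Conditions (i) and (ii) pass to the limit.
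\end{proof}

\section{The proof of Theorem 1.2}

Deforming a gradient expander gives a solution of (2.1) which is not obviously gradient. Bamler and Chen \cite{BC} proved that the gradient property persists along $C^1$ families, and asked whether it always holds over a cone. The following argument gives what we need.

\begin{lemma}
Every expander $(M,g,V)$ asymptotic to $\gamma_\ep$ is gradient.
\end{lemma}

\begin{proof}
Let $\Delta_V=\Delta+\nabla_V$. By (2.5), $(\Delta_V-1)(r^2/4)$ is bounded. Using constants as barriers, we find $F$ with $\Delta_VF=F+2$ and $F-r^2/4$ bounded. By interior parabolic estimates, as in Lemma 2.3, the gradient of $F-r^2/4$ is also bounded. Hence $Z=V-\nabla F$ is bounded.

Write $\nabla_iV_j=R_{ij}+\frac12g_{ij}+\Omega_{ij}$ with $\Omega$ skew-symmetric. The contracted Bianchi identity and (2.1) give $\Delta V+Ric(V)=0$. Thus
$$\Delta_VV_j=\tfrac12V_j+V_i\Omega_{ij}.$$
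Differentiating $\Delta_VF=F+2$ gives
$$\Delta_V\nabla_jF=\tfrac12\nabla_jF+\nabla_iF\,\Omega_{ij}.$$
Subtract, and pair with $Z$. The skew term drops out, and we obtain
$$\Delta_V|Z|^2=2|\nabla Z|^2+|Z|^2.$$
Since $\Delta_V\log r\le C$, we have $|Z|^2\le C\sigma$ at a maximum point of $|Z|^2-\sigma\log r$. Letting $\sigma\to0$ gives $Z=0$.
\end{proof}

Now we describe $\cM$ near a given $P_0=(M,g_0,f_0)\in\cM_{\ep_0}$. Let $V_0=\nabla F_0$, and let $\chi(r)$ be a cut-off function supported near infinity and equal to $1$ for large $r$. Set
$$g^\ep=g_0+\chi\,(\gamma_\ep-\gamma_{\ep_0}),\qquad B(h)={\rm div}\,h-\tfrac12\nabla{\rm tr}\,h,$$
where the vector field $B(h)$ is computed with respect to $g_0$. Define
$$\Phi(\ep,h)=\cL_Vg-g-2Ric(g),\qquad\mbox{where }\ g=g^\ep+h,\quad V=V_0+B(h). \eqno(4.1)$$
Near infinity $\cL_{V_0}\gamma_\ep=\gamma_\ep$, and the only term with an unbounded coefficient is the linear term $\nabla_{V_0}h$. So $\Phi$ is a real-analytic map from a neighborhood of $(\ep_0,0)$ in $\mathbb R\times\cD^0$ to $\cE^0$. The standard formula for the variation of the Ricci tensor gives $D_h\Phi(\ep_0,0)=L$.

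\begin{proposition}
There is a neighborhood $\cU$ of $(\ep_0,0)$ with the following property. Let $\mathcal Z$ consist of $(\ep_0,0)$ and the zeros of $\Phi$ in $\cU$ with $\ep<1$. There is a map $\mathcal Z\ni(\ep,h)\mapsto P(\ep,h)\in\cM_\ep$, with $P(\ep_0,0)=P_0$, such that:

{\rm(a)} it is injective and maps convergent sequences to convergent sequences;

{\rm(b)} if $P_i\in\cM_{\ep_i}$, $\ep_i<1$, and $P_i\to P(\ep_*,h_*)$, then $P_i=P(\ep_i,h_i)$ for large $i$, with $h_i\to h_*$;

{\rm(c)} $P(\ep,h)$ is nondegenerate if and only if $D_h\Phi(\ep,h)$ is invertible.
\end{proposition}

\begin{proof}
We shrink $\cU$ several times.

\smallskip
{\bf Step 1.} {\it Construction of $P(\ep,h)$.} The equation $\Phi=0$ is strongly elliptic on $\cU$. So a zero $h$ is smooth, with uniform bounds on compact sets. Near infinity put $h_{ij}(x,t)=h_{ij}(x/\sqrt t)$, and let $B_t$ be $B(h(t))$ computed with respect to $g_0(t)$. Then $g(t)=g_0(t)+\gamma_\ep-\gamma_{\ep_0}+h(t)$ satisfies
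$$\partial_tg=-2Ric+\cL_{B_t}g.$$
On $\{1<r<4\}\times(0,t_0]$, this is a strongly parabolic quasilinear system for $h(t)$ whose coefficients are smooth up to $t=0$. Since $h\in\cD^0$, we have $|h(t)|\le Ct$, and $\partial h$, $\partial^2h$, $\partial_th$ are bounded. In particular $h$ and $\partial h$ are H\"older continuous in space-time. The local Schauder estimates up to the initial time \cite[Chapter VII]{LSU} and bootstrapping show that $h(t)$ is smooth up to $t=0$, with uniform bounds. Thus $h\in\cS$. Moreover, a sequence of zeros which converges in $\mathbb R\times\cD^0$ converges smoothly up to $t=0$, and hence in $\mathbb R\times\cS$.

Let $\Theta_t$ be the flow of $-B_t$ with $\Theta_0={\rm id}$. By scale invariance, $\Theta_t(x)=\sqrt t\,\Theta(x/\sqrt t)$ for an equivariant embedding $\Theta$ of a fixed region $\{r>r_1\}$. Differentiating at $t=1$ gives $\Theta^*V=\frac12r\partial_r$. Since $B_0=0$, we have $\Theta-{\rm id}\in\cS$ on that region, and it depends continuously on $(\ep,h)$. The Ricci flow $\Theta_t^*g(t)$ is smooth up to $t=0$, with initial value $\gamma_\ep$. So, in the coordinates at infinity given by $\Theta$, the expander $(M,g,V)$ is asymptotic to $\gamma_\ep$. It is gradient by Lemma 4.1. Its curvature is uniformly close to that of $g_0$, so $a_1+a_2\ge0$ by Lemma 3.1. This defines $P(\ep,h)$ and proves the continuity assertion in (a).

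\smallskip
{\bf Step 2.} {\it Fixing the gauge.} For a small vector field $\xi\in\cD^1$, let $\psi_\xi=\exp(\xi)$, where $\exp$ belongs to a fixed invariant metric which is Euclidean near infinity. For a small symmetric 2-tensor $H\in\cS$ and a vector field $U\in\cS$, put
$$G(\ep,H,U;\xi)=\psi_\xi^*(V_0+U)-V_0-B\big(\psi_\xi^*(g^\ep+H)-g^\ep\big).$$
Near infinity $\psi_\xi(x)=x+\xi(x)$, and
$$\psi_\xi^*V_0-V_0=(I+\partial\xi)^{-1}\big(\tfrac12\xi-\partial_{V_0}\xi\big),\qquad\partial_{V_0}\partial\xi=\partial(\partial_{V_0}\xi)-\tfrac12\partial\xi.$$
The first formula shows that $G$ takes values in $\cE^1$ and is $C^1$ in $\xi$, with $G$ and $D_\xi G$ continuous in all variables. The second shows that $\psi_\xi^*(g^\ep+H)-g^\ep$ lies in $\cD^0$ and depends continuously on the data. At $(\ep_0,0,0;0)$,
$$D_\xi G=\cL_\xi V_0-B(\cL_\xi g_0)=-(\Delta_f-\tfrac12)\xi, \eqno(4.2)$$
which is an isomorphism by Lemma 2.3. So for $(\ep,H,U)$ near $(\ep_0,0,0)$, the equation $G=0$ has a unique small solution $\xi$, which depends continuously on $(\ep,H,U)$. For $(\ep,h)\in\mathcal Z$ and $(H,U)=(h,B(h))$, this solution is $\xi=0$.

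\smallskip
{\bf Step 3.} {\it Proof of {\rm(a)} and {\rm(b)}.} Suppose $P(\ep,h)=P(\ep,h')$, by an isometry $\psi$ with $\psi^*g'=g$. Then $\psi=\Theta'\circ\Theta^{-1}$ near infinity. Both sides intertwine the flows of $V$ and $V'$, so this holds on a fixed exterior region. On the remaining compact set, $\psi$ tends smoothly to the identity as $\cU$ shrinks, because any limit is an isometry of $g_0$ which is the identity on an open set. Thus $\psi=\psi_\xi$ with $\xi$ small in $\cD^1$, and $G(\ep,h',B(h');\xi)=0$. By Step 2, $\xi=0$, and so $h=h'$.

In the situation of (b), transplant $P_i$ to $M$ so that its coordinates at infinity are given by the map $\Theta_*$ of $(\ep_*,h_*)$. By the definition of convergence, its metric and vector field are $g^{\ep_i}+H_i$ and $V_0+U_i$, where $H_i\to h_*$ and $U_i\to B(h_*)$ in $\cS$. Step 2 gives $\xi_i\to0$ such that
$$h_i=\psi_{\xi_i}^*(g^{\ep_i}+H_i)-g^{\ep_i}$$
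satisfies $\Phi(\ep_i,h_i)=0$, and $h_i\to h_*$ in $\cD^0$. Let $\Theta_i$ be the map of $(\ep_i,h_i)$. Near infinity, $\Theta_*^{-1}\circ\psi_{\xi_i}\circ\Theta_i$ commutes with dilations and equals ${\rm id}+o(r)$. So it is the identity, and $P_i=P(\ep_i,h_i)$.

\smallskip
{\bf Step 4.} {\it Proof of {\rm(c)}.} The spaces $\cE^m$ and $\cD^m$ of $(g,V)$ coincide with those of $(g_0,V_0)$. Let $\mathcal K\subset\cD^0\times\cE^1$ be the space of solutions $(H,U)$ of the linearization of (2.1) at $(g,V)$. It contains
$$\mathcal K_0=\{(\cL_\xi g,\cL_\xi V):\ \xi\in\cD^1\}.$$
The kernel of $D_h\Phi(\ep,h)$ is the subspace $\{U=B(H)\}$ of $\mathcal K$. The kernel of the operator $L$ of $g$ is the subspace $\{U=B_g(H)\}$, where $B_g$ is computed with respect to $g$. The maps
$$\xi\mapsto\cL_\xi V-B(\cL_\xi g)\qquad\mbox{and}\qquad\xi\mapsto\cL_\xi V-B_g(\cL_\xi g)$$
are isomorphisms $\cD^1\to\cE^1$: the first by Step 2, and the second by (4.2) applied to $g$. So both kernels are isomorphic to $\mathcal K/\mathcal K_0$. Both operators are Fredholm of index zero, and (c) follows.
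\end{proof}

Call a zero of $\Phi$ {\it regular} if $D_h\Phi$ is invertible there. The next lemma is the classical fact behind analytic global bifurcation theory \cite{Dan}. It replaces a transversality argument.

\begin{lemma}
In a suitable neighborhood of $(\ep_0,0)$, the regular zeros of $\Phi$ with $\ep\ne\ep_0$ form finitely many disjoint continuous graphs over intervals $(\ep_0-\eta,\ep_0)$ and $(\ep_0,\ep_0+\eta)$. Each graph tends to $(\ep_0,0)$, and the numbers of graphs on the two sides have the same parity.
\end{lemma}

\begin{proof}
By the Lyapunov--Schmidt reduction, we may replace $\Phi$ by a real-analytic germ $\varphi:\mathbb R\times\mathbb R^d\to\mathbb R^d$, with corresponding zeros and regular zeros. Complexify $\varphi$. Let $Z$ be the union of those irreducible components of the germ $\{\varphi=0\}$ on which $\det D_h\varphi$ does not vanish identically. By the implicit function theorem, each of them is a curve on which $\ep$ is not constant.

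After shrinking, $Z$ is therefore a branched covering of a disc about $\ep_0$, of some finite degree $N\ge0$, with no point other than $(\ep_0,0)$ over $\ep_0$. Over the punctured disc it is unbranched and consists exactly of the regular zeros. Over each of the two real intervals, complex conjugation permutes the $N$ sheets, and the real sheets are the fixed ones. Their number is congruent to $N$ modulo $2$.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Let $n(\ep)$ be the number of nondegenerate elements of $\cM_\ep$. By Proposition 3.1 and Theorem 3.1, the elements of $\cM_\ep$ converge to the K\"ahler expander as $\ep\to1$. Since that expander is nondegenerate, Proposition 4.1 and the implicit function theorem give
$$n(\ep)=1\quad\mbox{for $\ep$ close to }1. \eqno(4.3)$$

Fix $\ep_0\in(0,1)$. Let $S\subset\cM_{\ep_0}$ be the set of limits of nondegenerate elements $P_i\in\cM_{\ep_i}$ with $\ep_i\ne\ep_0$. We claim that $S$ is finite. Otherwise, by Theorem 3.1, distinct points of $S$ converge to some $P_0\in\cM_{\ep_0}$. By Proposition 4.1 at $P_0$, they have the form $P(\ep_0,h_j)$ with $0\ne h_j\to0$, and each $(\ep_0,h_j)$ is a limit of regular zeros with $\ep\ne\ep_0$. This contradicts Lemma 4.2.

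By Theorem 3.1 and Proposition 4.1, for $\ep\ne\ep_0$ close to $\ep_0$, the nondegenerate elements of $\cM_\ep$ correspond bijectively to the graphs over $\ep$ given by Lemma 4.2 at the points of $S$. Thus $n(\ep)$ is finite and has constant parity on a punctured neighborhood of $\ep_0$. This holds for every $\ep_0\in(0,1)$. So, by (4.3), $n(\ep)$ is odd outside a discrete subset of $(0,1)$. Hence $\cM_\ep\ne\emptyset$ for a dense set of $\ep$, and then for all $\ep\in(0,1]$ by Theorem 3.1.
\end{proof}

\section{The proof of Theorem 1.1}

We first show that, for small $\ep$, an expander in $\cM_\ep$ looks like a round neck from infinity all the way down to the level where $R$ becomes comparable to $F$.

Let $\ep<1$. At a point where $\nabla F\ne0$, let $Rm_{cyl}$ be the curvature tensor of a round cylinder $\mathbb R\times S^3$ with scalar curvature $1$ and axis $\nabla F$. Define the scale-invariant quantity
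$$\cP=\frac{|Rm-R\cdot Rm_{cyl}|}R+\frac{|\nabla R|}{R^{3/2}}+\frac{|\Delta R|}{R^2}.$$
Fix a sufficiently small absolute constant $\eta_0>0$. Where $\cP\le\eta_0$, we have $|Ric|^2=(\frac13+O(\eta_0))R^2$, and therefore
$$\tfrac12R^2\le\partial_tR=\Delta R+2|Ric|^2\le R^2. \eqno(5.1)$$
Suppose that $\nabla F\ne0$ and $\cP\le\eta_0$ on $\{F\ge F(x)\}$. Then the gradient line from $x$ goes to infinity, so $x\in\cC$, and (5.1) holds at $(x,t)$ for $0<t\le1$. Thus $R(x,0)^{-1}\ge R(x,1)^{-1}+\frac12$. For $\ep\le\frac13$ this gives
$$R(x)\ge\frac5{(\ep r(x))^2}\qquad\mbox{and}\qquad(\ep r(x))^2\ge2. \eqno(5.2)$$

\begin{lemma}
As $\ep\to0$, we have $\cP\to0$ on $\{\ep r\ge C_1\}$, uniformly over $\cM_\ep$.
\end{lemma}

\begin{proof}
Let $\ep_i\to0$ and $\ell_i=\ep_ir(x_i)\ge C_1$. Rescale the flows by $\ell_i^{-2}$. The initial metrics, based at $x_i$, converge to the unit cylinder $\mathbb R\times S^3/\Gamma$, with $\partial_r$ along the axis. By (3.4), the flows subconverge for times in $[0,C_1^{-2}]$ to a complete flow with bounded curvature. By uniqueness \cite{CZ}, this is the shrinking cylinder. The original time $1$ has become $\ell_i^{-2}\le C_1^{-2}$. Hence $\cP(x_i)\to0$.
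\end{proof}

\begin{proposition}
For each $0<\eta\le\eta_0$ there is $0<\delta(\eta)\le\eta$ with the following property. If $(M,g,f)\in\cM_\ep$ with $\ep\le\delta(\eta)$, and $R\le\delta(\eta)F$ on $\{F\ge s\}$, then $\cP\le\eta$ on $\{F\ge s\}$.
\end{proposition}

\begin{proof}
Note that $\nabla F\ne0$ on $\{F\ge s\}$, by (2.2). Suppose the statement fails for a sequence $\delta_i\to0$. By Lemma 5.1 there are points $x_i$ with $\ep_ir(x_i)<C_1$ such that, with $s_i=F(x_i)$,
$$\cP(x_i)=\eta,\qquad\mbox{while}\quad\cP\le\eta\ \mbox{ and }\ R\le\delta_iF\quad\mbox{on }\{F\ge s_i\}.$$
Put $Q_i=R(x_i)$. By (5.2), $Q_i\ge5/C_1^2$, and we may assume $Q_i\to\tau\in(0,\infty]$. We work with the rescaled flows $\tilde g(t)=Q_i\,g(1+t/Q_i)$, $-Q_i<t\le0$, and the functions $\tilde F=F\circ\phi_{1+t/Q_i}$. They satisfy
$$\nabla^2\tilde F=Ric+\frac{\tilde g}{2(Q_i+t)},\qquad\partial_t\tilde F=-|\nabla\tilde F|^2,\qquad|\nabla\tilde F|^2\le\frac{\tilde F}{Q_i+t}. \eqno(5.3)$$
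In the region $\{\tilde F\ge s_i\}$ we also have $|\nabla\tilde F|^2\ge s_i/(2Q_i)\ge1/(2\delta_i)$.

\smallskip
{\bf Step 1.} {\it A local limit.} Let $0<\theta\le2/C_1^2$ be a small constant. By (5.3), $\tilde F(x_i,-\theta)\ge s_i(1+\theta/(2Q_i))$. The gradient bound in (5.3) then shows that, at time $-\theta$, the distance from $x_i$ to $\{\tilde F<s_i\}$ is at least $\theta/(5\sqrt{\delta_i})$. So for large $i$ the ball $B_i=B_{\tilde g(-\theta)}(x_i,40)$ lies in $\{\tilde F\ge s_i\}$ at all times $t\le-\theta$.

By (5.1) and $|\nabla R^{-1/2}|\le\eta_0/2$, we have $\frac12\le R\le2$ on $B_i$ at time $-\theta$, and $R\le2$ at earlier times. Also $|Rm|\le CR$ there. By (3.1) and Proposition 2.2, we can fix $\theta$ so small that the curvature stays uniformly bounded up to time $0$ on the concentric ball of radius $30$. Hence, on the ball of radius $20$, the flows subconverge smoothly to a limit flow defined for $-\tau<t\le0$.

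\smallskip
{\bf Step 2.} {\it The limit splits.} By (5.3), on compact time intervals $\nabla^2\tilde F$ is bounded, and $|\nabla\tilde F|$ is comparable to $\sqrt{s_i/Q_i}\to\infty$. So the forms $\sqrt{Q_i/s_i}\,d\tilde F$ subconverge to nonzero parallel forms $\beta(t)$. They satisfy
$$\partial_t\beta=-2Ric(\beta)-\frac\beta{\tau+t}=-\frac\beta{\tau+t}.$$
Thus $\ker\beta$ is a parallel distribution which does not depend on $t$.

At time $-\theta$, the second fundamental form of the level set of $\tilde F$ through $x_i$ tends to zero. By the Gauss equation, this level set has $Ric\ge\frac18$ inside $B_i$. By Myers' argument, its component through $x_i$ stays within distance $4\pi$ of $x_i$. So the leaf $N$ of $\ker\beta$ through the base point is compact. Near $N$, the limit flow is the product of an interval and a three-dimensional Ricci flow on $N$.

\smallskip
{\bf Step 3.} {\it The cross-section is round.} For $t\le-\theta$ we have $R>0$ and $Ric\ge\frac14Rg$ on $N$, by (5.1) and $\cP\le\eta_0$. If $\tau=\infty$, then $N$ has constant curvature by Proposition 2.4. If $\tau<\infty$, apply (5.2) to the points $\phi_{1-\theta/Q_i}(y)$, $y\in B_i$. This gives $\ep_ir(y)\ge1$. By Lemma 5.1, $\cP\to0$ on $B_i$ at all original times at most $C_1^{-2}$. So $N$ has constant curvature for $t$ close to $-\tau$.

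In both cases $N$ remains round up to time $0$. Hence $\cP(x_i)\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
By Theorem 1.2, choose $(M_i,g_i,f_i)\in\cM_{\ep_i}$ with $\ep_i\to0$. Put $\delta_0=\delta(\eta_0)$.

\smallskip
{\bf Step 1.} {\it The core.} The set $\{R\ge\delta_0F_i\}$ is compact and contains all critical points of $F_i$. Let $x_i$ maximize $F_i$ on it, and put $s_i=F_i(x_i)$. Since $F_i$ has no local maximum, $R(x_i)=\delta_0s_i$ and $R\le\delta_0F_i$ on $\{F_i\ge s_i\}$. By Proposition 5.1,
$$\cP\le\eta_0\quad\mbox{on }\{F_i\ge s_i\}. \eqno(5.4)$$
By (2.2), $\partial_t(tF_i\circ\phi_t)=R\circ\phi_t\ge0$. Letting $t\to0$ gives $F_i\ge r^2/4$ on $\cC$. So (5.2) shows that $s_i\ge1/(2\ep_i^2)\to\infty$.

Let $K_i=\{F_i\le s_i\}$ and $\Sigma_i=\partial K_i$. The gradient flow identifies $\{F_i\ge s_i\}$ equivariantly with $\Sigma_i\times[0,\infty)$. In particular $\Sigma_i\cong S^3/\Gamma$. On the intrinsic ball in $\Sigma_i$ of radius $40R(x_i)^{-1/2}$ about $x_i$, (5.4) shows that $R$ is within a factor $2$ of $R(x_i)$. There the second fundamental form satisfies
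$$|{\rm II}|^2\le\frac{|Ric+\frac12g_i|^2}{|\nabla F_i|^2}\le C\delta_0R$$
with an absolute constant $C$. So $Ric_{\Sigma_i}\ge R(x_i)/8$ on this ball, and by Myers' argument the ball is all of $\Sigma_i$. With Bishop's inequality we obtain
$$R\ge\tfrac12\delta_0s_i\ \mbox{ on }\Sigma_i,\qquad{\rm area}(\Sigma_i)\le Cs_i^{-3/2}.$$
Since $\Delta_fR\le0$, the lower bound for $R$ holds throughout $K_i$. Therefore
$$\tfrac12\delta_0s_i\vol(K_i)\le\int_{K_i}\Delta F_i=\int_{\Sigma_i}|\nabla F_i|\le Cs_i^{-1}. \eqno(5.5)$$

\smallskip
{\bf Step 2.} {\it The limit.} Let $\hat g_i=s_ig_i$ and $u_i=F_i-s_i$. With respect to $\hat g_i$,
$$Ric+\frac{\hat g_i}{2s_i}=\nabla^2u_i,\qquad R+|\nabla u_i|^2=1+\frac{u_i}{s_i}.$$
By (3.3), $|Rm|\le C$ on $\{F_i\le2s_i\}$, and this set contains balls about $x_i$ of radii tending to infinity. The volume of $K_i$ is bounded by (5.5), and the diameter of $\Sigma_i$ is bounded. So by (3.1) the connected sets $K_i$ have bounded diameter.

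A subsequence of $(M_i,\hat g_i,u_i,x_i)$ thus converges smoothly and equivariantly to a complete limit $(M,g,u)$ with
$$Ric=\nabla^2u,\qquad R+|\nabla u|^2=1.$$
This is a gradient steady soliton with potential $f=-u$. On $\{u\ge0\}$ we have $|\nabla u|^2\ge1-\delta_0$. The set $\{u\le0\}$ is compact and equivariantly diffeomorphic to $K_i$ for large $i$, and $\{u\ge0\}$ is a product collar. Hence $u$ is proper, and $M$ is equivariantly diffeomorphic to $X$. The entropy bound of Proposition 3.2 passes to the limit, which proves (a). Also $a_1+a_2\ge0$, and $R\ge\delta_0/2$ on $\{u\le0\}$. So $R>0$ everywhere, by the strong maximum principle.

\smallskip
{\bf Step 3.} {\it The asymptotics.} On $\{F_i\ge s_i\}$, (2.2) and (5.1) give $\langle\nabla R,\nabla F_i\rangle\le-R^2/2$ for the metric $g_i$. Integrating along gradient lines and using $|\nabla F_i|^2\le F_i$, we find
$$\frac{F_i}R\ge\frac{F_i}2\log\frac{F_i}{s_i}\ge\frac{F_i-s_i}2.$$
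So, for each $\eta\le\eta_0$ and large $i$, Proposition 5.1 applies on $\{u_i\ge2/\delta(\eta)\}$. Hence $\cP\to0$ at infinity on $M$. In particular $|Rm|\le CR$ on $M$, and
$$\langle\nabla R^{-1},\nabla u\rangle=\frac{\Delta R+2|Ric|^2}{R^2}\longrightarrow\frac23.$$
It follows that $R\to0$, $|\nabla u|\to1$, $u/d(x_0,\cdot)\to1$ and $uR\to\frac32$.

Now rescale by $R(x_j)$, where $x_j\to\infty$. Since $\cP\to0$, (3.1), (5.1) and Shi's estimates give complete smooth limits with $R\equiv1$ and $Rm=Rm_{cyl}$. The fields $\nabla u/|\nabla u|$ converge to a parallel field. So every limit is the product of a line and a round metric on the level set $S^3/\Gamma$, and such a metric is unique up to isometry. This proves (c). By (c), $a_1+a_2>0$ near infinity. The steady version of (2.4) and the strong maximum principle then give (b).

\smallskip
{\bf Step 4.} {\it The converse.} Now allow $b_i\ge2$, and let $(g,f)$ be a $T$-invariant gradient steady soliton on $X(b_1,\dots,b_k)$ with $a_1+a_2>0$. The $i$-th sphere $S$ is a component of the fixed set of a circle, so it is totally geodesic. Take an oriented orthonormal frame with $e_1,e_2$ tangent to $S$. Let $K_{jl}$ be the sectional curvatures, and let $\omega=(e_1\wedge e_2+e_3\wedge e_4)/\sqrt2$. Then
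$$A(\omega,\omega)=\tfrac12(K_{12}+K_{34})+R_{1234},\qquad-\Delta_Sf=R_{11}+R_{22}=\tfrac R2+K_{12}-K_{34}.$$
The Gauss--Bonnet formulas for the tangent and normal bundles of $S$ give
$$2\pi(2-b_i)=\int_S(K_{12}+R_{1234})=\int_S\Big(A(\omega,\omega)-\frac R4\Big)\le-\int_S(a_1+a_2)<0.$$
Thus $b_i\ge3$ for all $i$.
\end{proof}

\end{document}
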